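\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\AAA}{\mathfrak{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{A uniform spectral gap for continuum insulators with hard-core interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider fermions in continuous space whose one-particle Schr\"odinger operator has a spectral gap at the Fermi energy. The particles interact through a repulsive pair potential of finite range and arbitrary height; hard disks and hard spheres are included. We prove that, if the scattering length is small, the many-body Hamiltonian has a unique ground state and a spectral gap bounded from below \emph{independently of the volume}. The bound can be taken arbitrarily close to the gap of the ideal gas. Correlations decay exponentially, uniformly down to zero temperature, and in two dimensions the flux-averaged Hall conductance is that of the ideal gas. The proof combines a weighted energy estimate for differences of heat semigroups with an exact decoupling of distant regions of space-time.
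\end{abstract}

\section{Introduction: Model and Results}

This paper concerns insulators formed by fermions that move in continuous space and repel each other strongly at short distances. Examples are hard spheres filling the lowest band of a periodic potential, and hard disks filling several Landau levels. Without the repulsion, the ground state is a Slater determinant, separated from the excited states by a gap. We ask whether this gap survives the repulsion in arbitrarily large systems. One expects that it does whenever the scattering length is small, however high the potential is.

Earlier answers require the interaction to be weak. For gapped free fermions on a lattice, stability of the gap was proven by Hastings \cite{H}, De Roeck and Salmhofer \cite{DS}, and Koma \cite{K}; for the Hall conductivity see \cite{GMP}. Yarotsky \cite{Y} treated form-bounded perturbations of lattice systems with a product ground state. Feldman, Kn\"orrer and Trubowitz \cite{FKT} constructed the Green functions of weakly coupled continuum insulators with an ultraviolet cutoff. Closest to our problem is recent work of Del Vecchio, Fr\"ohlich and Pizzo \cite{DFP}. They prove a gap that is uniform in the volume and in the lattice spacing for a one-dimensional model of particles and holes with weak, locally bounded interactions, and they explain an extension to higher dimensions. For hard cores, Ginibre's expansion \cite{G} converges at small activity, far from the regime of filled bands. There are also precise estimates of the energy and pressure of the dilute homogeneous gas; see \cite{LSS}, \cite{Se}, \cite{HSS}. Their errors are proportional to the volume, so estimates of that kind cannot detect a gap.

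Here we prove stability of the gap assuming only that the scattering length is small. There is no ultraviolet cutoff, and the interaction need not be form-bounded, or even densely defined. We need neither periodicity nor localized Wannier functions. To our knowledge, no volume-independent gap was previously known for band insulators or filled Landau levels of hard spheres or disks.

\subsection{A family of Fermi gases}

Let $\Lambda=(\mathbb{R}/L\mathbb{Z})^d$, with $d\geq1$ and $L\geq10$. The one-particle space $\mathfrak h$ consists of the square-integrable sections of $\mathcal L\otimes\mathbb C^q$. Here $q$ is the number of spin states, and $\mathcal L$ is a Hermitian line bundle over $\Lambda$ with a smooth unitary connection, locally $\nabla_A=\nabla-iA$. The one-particle Hamiltonian is
\[
h:=\nabla_A^*\nabla_A+V ,
\]
where $V$ is a smooth function with values in the Hermitian $q\times q$ matrices. The chemical potential is included in $V$. We assume that, for some constants $b_\alpha<\infty$ and $g>0$,
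\begin{gather}
\|\partial^\alpha V\|_\infty+\|\partial^\alpha (dA)\|_\infty\leq b_\alpha\quad\text{for every multi-index }\alpha,\label{smooth}\\
\sigma(h)\cap(-g,g)=\emptyset .\label{gap}
\end{gather}
Periodic potentials with the Fermi energy in a band gap satisfy these conditions on commensurate tori. So does a constant magnetic field in $d=2$ with the Fermi energy between two Landau levels. In both cases one may add smooth disorder that leaves the gap open. We denote by $N_0$ the number of negative eigenvalues of $h$.

The pair potential is an even measurable function
\begin{equation}\label{pot}
w:\mathbb R^d\to[0,+\infty],\qquad w(y)=0\ \text{ outside the closed unit ball}.
\end{equation}
With $B_r$ the Euclidean ball of radius $r$, the \emph{scattering energy} of $w$ is
\[
\ee(w):=\inf\Big\{\int_{B_2}\big(|\nabla f|^2+\tfrac12 w|f|^2\big)\ :\ f-1\in H^1_0(B_2)\Big\}.
\]
If $w$ is radial with scattering length $a$, then $\ee(w)=4\pi a/(1-a/2)$ for $d=3$, and $\ee(w)=2\pi/\log(2/a)$ for $d=2$; see \cite[Appendix C]{LSSY}. For hard spheres or disks, $a$ is the diameter. (For $d=1$, small $\ee(w)$ excludes a hard core.)

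On the fermionic Fock space $\FF$ over $\mathfrak h$ we consider
\begin{equation}\label{ham}
H:=H_0+W,\qquad H_0:=\dG(h),\qquad W:=\sum_{i<j}w(y_i-y_j).
\end{equation}
The sum is a sum of closed forms, and $H$ is the associated self-adjoint operator on the closure of the form domain. In particular, wave functions vanish where $W=\infty$. The resolvent of $H$ and $e^{-\beta H}$ are extended by zero to the orthogonal complement. The Gibbs state is $\omega_\beta(O):=\Tr(e^{-\beta H}O)/\Tr e^{-\beta H}$, and $\omega_\infty$ is its limit as $\beta\to\infty$.

For $X\subseteq\Lambda$, let $\AAA(X)$ be the von Neumann algebra generated by the annihilation operators $a(f)$ with $f$ supported in $X$. It contains every bounded function of the configuration of particles in $X$, and $\AAA(\Lambda)$ contains all bounded operators on $\FF$.

\subsection{Main result}

Our result is the following theorem, whose proof is completed in Sect.~\ref{sec-conv} (Theorem \ref{th-main}).

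\begin{mainthm}
Assume \eqref{smooth}, \eqref{gap} and \eqref{pot}, and let $0<\gamma<g$. There are constants $\ee_0,\kappa,C>0$, depending only on $d,q,(b_\alpha),g$ and $\gamma$, such that the following holds whenever $\ee(w)\leq\ee_0$, for every $L\geq10$.
\begin{enumerate}
\item[(i)] $H$ has a unique ground state in $\FF$, and this state has $N_0$ particles.
\item[(ii)] The gap above the ground-state energy is at least $\gamma$. In the subspace of $N_0$ particles it is at least $2\gamma$.
\item[(iii)] Let $X_1,X_2$ be connected unions of unit lattice cubes, and let each $O_i\in\AAA(X_i)$ be even or odd. Then, for $10\leq\beta\leq\infty$,
\[
|\omega_\beta(O_1O_2)-\omega_\beta(O_1)\omega_\beta(O_2)|\leq C^{|X_1|+|X_2|}\|O_1\|\|O_2\|\,e^{-\kappa\dist(X_1,X_2)} .
\]
\end{enumerate}
\end{mainthm}

If $\pm g$ are the band edges, the two gaps in (ii) equal $g$ and $2g$ for the ideal gas. Thus only an arbitrarily small fraction of them is lost. The statement on the Hall conductance is Corollary \ref{cor-hall}.

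In Sect.~\ref{sec-exp} we expand the partition function in the set of space-time cells in which collisions take place. In Sect.~\ref{sec-coll} we prove that each such cell contributes a small factor. In Sect.~\ref{sec-dec} we decouple distant groups of cells. Sect.~\ref{sec-conv} contains the proof of convergence and its spectral consequences. Four technical lemmas are collected in Appendix \ref{app}.

\medskip
\noindent\textbf{Notation}

\smallskip
\noindent 1) We write the proof for integer $L$ and $\beta$. In general one replaces unit cubes by boxes with sides in $[1,2)$, which changes only the constants.

\smallskip
\noindent 2) We put $Q_x:=x+[0,1)^d$. A \emph{cell} $c=(n,x)$, with $n\in\mathbb Z/\beta\mathbb Z$ and $x\in(\mathbb Z/L\mathbb Z)^d$, is identified with $[n,n+1)\times Q_x$. Distances are periodic and taken in the maximum norm. By $Q_x^{(r)}$ and $\Gamma^{(r)}$ we mean the union of all cubes, respectively cells, whose labels are within distance $r$ of $x$, respectively of the set of cells $\Gamma$.

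\smallskip
\noindent 3) The letter $C$ denotes constants depending only on $d,q,(b_\alpha),g$ and $\gamma$.

\section{An expansion in space-time cells}\label{sec-exp}

\subsection{Definitions and algebraic aspects}

Let $M<\infty$ and $\tau\in[0,1]$. We set $w_M:=\min(w,M)$ and
\begin{equation}\label{reg}
W_x:=\tau\min\Big(M,\ \frac12\sum_{i\neq j}\one_{Q_x}(y_i)\,w_M(y_j-y_i)\Big),\qquad H^{\tau,M}:=H_0+\sum_xW_x .
\end{equation}
Each $W_x$ is a bounded, non-negative, even element of $\AAA(Q_x^{(1)})$. For $\tau=1$, the sum $\sum_xW_x$ increases pointwise to $W$ as $M\to\infty$. We work with $H^{\tau,M}$ until the proof of Theorem \ref{th-main}. All estimates are uniform in $\tau$ and $M$.

Let $R_1,\dots,R_p$ be bounded operators, each even or odd, and let $t_1,\dots,t_p\in[0,\beta)$. With $Z_0:=\Tr e^{-\beta H_0}$, the time-ordered expectation is
\begin{equation}\label{time-ord}
\langle R_1(t_1)\cdots R_p(t_p)\rangle_0:=\pm\frac1{Z_0}\Tr\Big(e^{-(\beta-t_{\pi1})H_0}R_{\pi1}\,e^{-(t_{\pi1}-t_{\pi2})H_0}\cdots R_{\pi p}\,e^{-t_{\pi p}H_0}\Big).
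\end{equation}
The permutation $\pi$ puts the times in decreasing order and keeps the written order at equal times. The sign is that of the induced permutation of the odd factors. By H\"older's inequality,
\begin{equation}\label{holder}
|\langle R_1(t_1)\cdots R_p(t_p)\rangle_0|\leq\prod_j\|R_j\| .
\end{equation}
The expression \eqref{time-ord} is continuous under bounded strong convergence of the $R_j$. For creation and annihilation operators it obeys Wick's rule, with
\[
\langle a(f)(t)\,a^*(f')(t')\rangle_0=\langle f,G(t-t')f'\rangle,\qquad G(t)=-G(t-\beta)=\frac{e^{-th}}{1+e^{-\beta h}}\quad(0<t<\beta).
\]
This is the kernel of $G=D^{-1}$, where $D:=\partial_t+h$ acts on $L^2([0,\beta);\mathfrak h)$ with antiperiodic boundary conditions.

For a cell $c=(n,x)$ and a set of cells $\Gamma$ we introduce the symbols
\[
E_c:=\exp\Big(-\int_n^{n+1}W_x(t)\,dt\Big),\quad\chi_c:=E_c-1,\quad E_\Gamma:=\prod_{c\in\Gamma}E_c,\quad\chi_\Gamma:=\prod_{c\in\Gamma}\chi_c .
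\]
Inside $\langle\cdot\rangle_0$ they stand for their power series, which converge by \eqref{holder}. By Dyson's formula, inserting $E_Y$ in \eqref{time-ord} replaces the free semigroup by the propagator of $H_0+W^t_Y$, where
\[
W_Y^t:=\sum_{(n,x)\in Y}\one_{[n,n+1)}(t)\,W_x .
\]
In particular,
\begin{equation}\label{expansion}
Z_0^{-1}\Tr e^{-\beta H^{\tau,M}}=\Big\langle\prod_cE_c\Big\rangle_0=\sum_\Gamma\langle\chi_\Gamma\rangle_0 .
\end{equation}

\subsection{Weak potentials and hard cores: the strategy}

As in the expansion of Glimm, Jaffe and Spencer \cite{GJS}, the control of \eqref{expansion} has two parts:
\begin{enumerate}
\item[1)] a bound with one small factor for every cell of $\Gamma$;
\item[2)] an approximate factorization over distant parts of $\Gamma$.
\end{enumerate}
Alternating sums of semigroups like $\langle\chi_\Gamma\rangle_0$ also appear in \cite{Y}, where 2) follows from the product structure of the unperturbed system. For weakly interacting fermions, 1) and 2) are obtained together, by expanding in powers of $w$ and estimating determinants. For a hard core the terms of that series are infinite.

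Our substitute is based on the following observation. The evolutions with and without $W_x$ obey the same equation, except on configurations in which two particles collide near $Q_x$. These configurations form a set of small capacity. We therefore multiply the difference of the two evolutions by $\lambda\phi_x$, where $\phi_x$ cuts off the collisions and $\lambda$ is large. The product stays bounded in norm, because the gradient of $\lambda\phi_x$ is controlled by a small part of the kinetic energy. Hence the difference is of order $1/\lambda$. (Trading a hard core for kinetic energy goes back to Dyson \cite{Dy}, and the weighted estimate is of the type used by Davies \cite{Da}.)

To make this precise, let $\xi_x$ be the translates of a fixed smooth function with $0\leq\xi_x\leq1$, equal to $1$ on $Q_x^{(3)}$ and supported in $Q_x^{(4)}$. The local kinetic energy is
\[
K_x:=\dG(k_x),\qquad k_x:=\nabla_A^*\xi_x^2\nabla_A+\xi_x^2 .
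\]
If $\ee(w)\leq\ee_0$, Lemma \ref{lem-many} provides a symmetric function $\phi_x$ of the configuration, with values in $[0,1]$, which depends only on the particles in $Q_x^{(3)}$ and is Lipschitz for each particle number. It satisfies the form inequality
\begin{equation}\label{U}
U_x:=|\nabla\phi_x|^2+\phi_x^2W_x+(1-\phi_x)\ \leq\ \delta K_x,\qquad\delta:=\frac{C}{|\log\ee_0|} .
\end{equation}
The gradient is taken in all particle coordinates. By Lemma \ref{lem-free}, there is $c_0=c_0(d)>0$ such that
\begin{equation}\label{free}
\Tr\exp\Big[-\beta\Big(H_0-c_0\sum_{j=1}^pK_{x_j}\Big)\Big]\leq e^{C\beta p}Z_0
\end{equation}
for every list $x_1,\dots,x_p$ in which no label occurs more than twice.

\section{Collisions in a prescribed set of cells: control of $\chi_\Gamma$}\label{sec-coll}

The next theorem is the main estimate. It allows for additional operators at a distance from $\Gamma$, which are needed for the decoupling.

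\begin{thm}\label{th-coll}
For every $\varepsilon\in(0,1)$ there is $\ee_0>0$, independent of $L,\beta,\tau$ and $M$, such that the following holds if $\ee(w)\leq\ee_0$. Let $\Gamma$ and $\Delta$ be disjoint sets of cells, and let $R_j,t_j$ be as in \eqref{time-ord}. Assume that $R_j$ commutes with $\phi_x$ whenever $(n,x)\in\Gamma$ and $t_j\in[n,n+2]$ modulo $\beta$. Then
\begin{equation}\label{coll}
|\langle\chi_\Gamma E_\Delta\,R_1(t_1)\cdots R_p(t_p)\rangle_0|\leq\varepsilon^{|\Gamma|}\prod_j\|R_j\| .
\end{equation}
\end{thm}

\begin{proof}
\emph{Opening the time circle.} By cyclicity of the trace, the left side of \eqref{coll} is invariant under integer translations of time. Since $\beta\geq10$, we may assume that at most $|\Gamma|/10$ cells of $\Gamma$ lie in the last layer, $n=\beta-1$. Writing $\chi_c=E_c-1$ for these cells produces at most $2^{|\Gamma|/10}$ terms of the same form, in which $\Gamma$ is replaced by a set of at least $9|\Gamma|/10$ cells. As $\varepsilon$ is arbitrary, it suffices to treat sets $\Gamma$ that miss the last layer.

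\medskip\noindent
\emph{Differences and weights.} Let $\Psi\in\FF$. For $Y\subseteq\Gamma$, let $\Psi_Y(t)$, $0\leq t\leq\beta$, start from $\Psi$, solve
\[
\partial_t\Psi_Y=-(H_0+W^t_{\Delta\cup Y})\Psi_Y ,
\]
and be multiplied by $R_j$ at time $t_j$, in the order prescribed by \eqref{time-ord}. For disjoint $S,Y\subseteq\Gamma$ define
\[
\Phi_{S,Y}:=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\Psi_{Y\cup S'} .
\]
For $c\in S$ we have
\begin{equation}\label{rec}
\Phi_{S,Y}=\Phi_{S\setminus c,\,Y\cup c}-\Phi_{S\setminus c,\,Y} .
\end{equation}
Away from the integers and the times $t_j$, these vectors are differentiable and belong to the domain of $H_0$. Collecting the terms that contain $W^t_c$, $c\in S$, and using \eqref{rec}, we get
\begin{equation}\label{eq-Phi}
\partial_t\Phi_{S,Y}=-(H_0+W^t_{\Delta\cup Y})\Phi_{S,Y}-\sum_{c\in S}W^t_c\,\big(\Phi_{S,Y}+\Phi_{S\setminus c,\,Y}\big).
\end{equation}
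Let $\lambda\geq1$. To $c=(n,x)\in\Gamma$ we assign the multiplication operator
\[
m_c(t):=\begin{cases}
0,&t<n,\\
\lambda\phi_x,&n\leq t\leq n+1,\\
\lambda\big[\phi_x+(t-n-1)(1-\phi_x)\big],&n+1\leq t\leq n+2,\\
\lambda,&t\geq n+2,
\end{cases}
\]
and we put $m_S:=\prod_{c\in S}m_c$. There are $3^{|\Gamma|}$ pairs $(S,Y)$. We define
\[
\VV(t):\FF\to\FF\otimes\mathbb C^{3^{|\Gamma|}},\qquad\VV(t)\Psi:=\big(m_S(t)\,\Phi_{S,Y}(t)\big)_{S,Y} .
\]
This operator has the following properties.
\begin{enumerate}
\item[a)] Initially, before any $R_j$ has acted, $\|\VV\Psi\|^2=2^{|\Gamma|}\|\Psi\|^2$.
\item[b)] The jump of $m_c$ at time $n$ has no effect, since $\Phi_{S,Y}=0$ up to that time if $c\in S$.
\item[c)] At time $t_j$, the operator $\VV$ is multiplied from the left by $R_j\otimes1$, because $R_j$ commutes with every $m_c(t_j)$.
\item[d)] The component $(\Gamma,\emptyset)$ of $\VV(\beta)$ is $\lambda^{|\Gamma|}$ times the operator whose trace occurs in \eqref{coll}. So the left side of \eqref{coll} is at most $\lambda^{-|\Gamma|}Z_0^{-1}\|\VV(\beta)\|_1$, where $\|\cdot\|_1$ is the trace norm.
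\end{enumerate}

\noindent
\emph{The energy inequality.} Let $\Gamma(t)$ be the set of $(n,x)\in\Gamma$ with $n<t<n+2$. By \eqref{U}, $m_S$ preserves the form domain of $H_0$, and
\[
\operatorname{Re}\langle m_S^2\Phi,H_0\Phi\rangle=\langle m_S\Phi,H_0m_S\Phi\rangle-\langle\Phi,|\nabla m_S|^2\Phi\rangle .
\]
We combine this identity with \eqref{eq-Phi}, drop $W^t_{\Delta\cup Y}\geq0$, and use $-\zeta^2+\zeta\zeta'\leq\zeta'^2/4$ pointwise in the terms with $W_c^t\geq0$. The result is
\begin{align}
\frac12\frac d{dt}\|m_S\Phi_{S,Y}\|^2\leq&-\langle m_S\Phi_{S,Y},H_0\,m_S\Phi_{S,Y}\rangle+\big\langle\Phi_{S,Y},\big(|\nabla m_S|^2+m_S\partial_tm_S\big)\Phi_{S,Y}\big\rangle\nonumber\\
&+\frac14\sum_{c\in S}\langle\Phi_{S\setminus c,Y},\,m_S^2W_c^t\,\Phi_{S\setminus c,Y}\rangle .\label{energy-1}
\end{align}
A given particle lies in $Q_x^{(3)}$ for at most $\nu:=2\cdot7^d$ cells $(n,x)\in\Gamma(t)$. By the Schwarz inequality,
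\[
|\nabla m_S|^2+m_S\partial_tm_S\leq\lambda^2\sum_{c=(n,x)\in S\cap\Gamma(t)}m_{S\setminus c}^2\,\big(\nu|\nabla\phi_x|^2+1-\phi_x\big).
\]
Moreover $m_S^2W^t_c\leq\lambda^2m_{S\setminus c}^2\phi_x^2W_x$, and $W_c^t=0$ unless $c\in\Gamma(t)$. By \eqref{rec}, $|\Phi_{S,Y}|^2\leq2|\Phi_{S\setminus c,Y\cup c}|^2+2|\Phi_{S\setminus c,Y}|^2$ pointwise. Hence the last two terms in \eqref{energy-1} are together bounded by
\[
2\nu\lambda^2\sum_{c=(n,x)\in S\cap\Gamma(t)}\ \sum_{Y'\in\{Y,\,Y\cup c\}}\langle m_{S\setminus c}\Phi_{S\setminus c,Y'},\,U_x\,m_{S\setminus c}\Phi_{S\setminus c,Y'}\rangle .
\]
When we sum over $(S,Y)$, each triple $(S\setminus c,Y',c)$ occurs at most once. We choose $\ee_0$ so small that $2\nu\lambda^2\delta\leq c_0$. Then \eqref{U} gives
\begin{equation}\label{energy-2}
\frac12\frac d{dt}\|\VV(t)\Psi\|^2\leq-\langle\VV(t)\Psi,(\widetilde H_t\otimes1)\VV(t)\Psi\rangle,\qquad\widetilde H_t:=H_0-c_0\sum_{(n,x)\in\Gamma(t)}K_x .
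\end{equation}

\noindent
\emph{The trace norm.} We follow the evolution of $k$-dimensional volumes, as in \cite{CF}. Let $e_1(t)\leq e_2(t)\leq\dots$ be the eigenvalues of $\widetilde H_t\otimes1$. Let $\mu_1\geq\mu_2\geq\dots$ be the singular values of the compact operator $\VV(\beta)$, with orthonormal right singular vectors $\Psi^1,\Psi^2,\dots$. If $\mu_k>0$, put
\[
\mathcal D_k(t):=\det\big(\langle\VV(t)\Psi^i,\VV(t)\Psi^j\rangle\big)_{i,j\leq k} .
\]
Then $\mathcal D_k(\beta)=(\mu_1\cdots\mu_k)^2$. The determinant is positive at all earlier times: if $\VV(t)\Psi=0$, then all $\Psi_Y(t)=\Phi_{\emptyset,Y}(t)$ vanish, and so $\VV(\beta)\Psi=0$.

To compute the logarithmic derivative at a given time $t$, we pass to a basis of the span of $\Psi^1,\dots,\Psi^k$ whose image under $\VV(t)$ is orthonormal. The logarithmic derivative is then the trace of the derivative of the Gram matrix. By \eqref{energy-2} and the min-max principle,
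\[
\frac12\frac d{dt}\log\mathcal D_k(t)\leq-\sum_{i\leq k}e_i(t).
\]
By c), the determinant is multiplied by at most $\|R_j\|^{2k}$ at time $t_j$. With a) and b) we conclude that, for all $k$,
\[
\prod_{i\leq k}\mu_i\leq\prod_{i\leq k}\mu_i',\qquad\mu_i':=2^{|\Gamma|/2}\Big(\prod_j\|R_j\|\Big)\exp\Big(-\int_0^\beta e_i(t)\,dt\Big).
\]
Both sequences are non-increasing, so these inequalities imply $\sum_i\mu_i\leq\sum_i\mu_i'$; see \cite[Chapter 1]{S2}. The operator $\widetilde H_t$ is constant between consecutive integers, and $\int_0^\beta|\Gamma(t)|\,dt=2|\Gamma|$. H\"older's inequality and \eqref{free} yield
\[
\sum_i e^{-\int_0^\beta e_i(t)dt}\leq\prod_{n=0}^{\beta-1}\Big(3^{|\Gamma|}\Tr e^{-\beta\widetilde H_{n+1/2}}\Big)^{1/\beta}\leq C^{|\Gamma|}Z_0 .
\]
By d), the left side of \eqref{coll} is at most $(C/\lambda)^{|\Gamma|}\prod_j\|R_j\|$, with $C$ independent of $\lambda$. We choose first $\lambda$ and then $\ee_0$.
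\end{proof}

\section{Decoupling of separated sets of cells}\label{sec-dec}

Two sets of cells are called \emph{separated} if their labels are at distance greater than $20$. The \emph{components} of a set of cells are the parts of its finest partition into pairwise separated sets.

Different components are correlated through the covariance $G$. We shall reproduce these correlations by inserting creation and annihilation operators at a distance from each component, where Theorem \ref{th-coll} permits them.

For every set of cells $\Gamma$ we fix smooth functions $\theta_\Gamma,\theta'_\Gamma$ on space-time, with derivatives bounded independently of $\Gamma$, such that
\[
\theta_\Gamma=1\text{ on }\Gamma^{(4)},\quad\operatorname{supp}\theta_\Gamma\subseteq\Gamma^{(5)},\qquad\theta'_\Gamma=1\text{ on }\Gamma^{(6)},\quad\operatorname{supp}\theta'_\Gamma\subseteq\Gamma^{(7)} .
\]
They are obtained by mollifying indicator functions. We call $\Gamma^{(7)}\setminus\Gamma^{(4)}$ the \emph{collar} of $\Gamma$.

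Let $\Gamma_1,\dots,\Gamma_k$ be pairwise separated, with cutoff functions $\theta_i,\theta'_i$. We define
\begin{equation}\label{def-T}
T_{ij}:=[D,\theta_i]\,G\,[\theta_j',D]\quad(i\neq j),\qquad T_{ii}:=0 .
\end{equation}
The commutators are first-order differential operators supported in the collars. Thus $T_{ij}$ is the sum of the blocks $\one_bT_{ij}\one_{b'}$, where the cells $b=(n,x)$ and $b'=(n',x')$ run through the collars of $\Gamma_i$ and $\Gamma_j$. Put $\gamma':=(\gamma+g)/2$. Lemma \ref{lem-green} bounds all derivatives of the kernel of $T_{ij}$ near $b\times b'$. Cutting the kernel off smoothly and expanding it in a Fourier series, we find
\begin{equation}\label{block}
\|\one_bT_{ij}\one_{b'}\|_1\leq Ce^{-\gamma'|n-n'|-2\kappa|x-x'|} .
\end{equation}
We fix a singular value decomposition of every block and write
\[
T_{ij}=\sum_\ell\sigma_\ell\,|u_\ell\rangle\langle v_\ell| .
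\]
The index $\ell$ is called a \emph{line} from $\Gamma_j$ to $\Gamma_i$. The functions $u_\ell$ and $v_\ell$ are unit vectors supported in single cells $b_\ell$ and $b'_\ell$. The \emph{legs} of $\ell$ are
\[
a^*[u_\ell]:=\int a^*(u_\ell(t))(t)\,dt,\qquad a[v_\ell]:=\int a(v_\ell(t))(t)\,dt .
\]
Since $\|a(f)\|=\|f\|$ and $\int\|u_\ell(t)\|\,dt\leq1$, a leg contributes a factor of at most $1$ in \eqref{holder} and \eqref{coll}. For $i<j$, let $\mathcal T_{ij}$ be the sum of $\sigma_\ell\,a^*[u_\ell]a[v_\ell]$ over all lines between $\Gamma_i$ and $\Gamma_j$, in both directions. It depends only on $\Gamma_i$ and $\Gamma_j$.

Consider a product of symbols $R(t)$, each located in one of the disjoint regions $\Gamma_i^{(7)}$. Its \emph{decoupled expectation} $\langle\cdot\rangle_\otimes$ is obtained by sorting the factors according to $i$, with the sign of the permutation of the odd factors, and multiplying the $k$ expectations $\langle\cdot\rangle_0$. Since $\langle\cdot\rangle_0$ vanishes on odd products,
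\begin{equation}\label{factor}
\langle FF'\rangle_\otimes=\langle F\rangle_\otimes\langle F'\rangle_\otimes\quad\text{if $F$ and $F'$ involve disjoint sets of indices }i .
\end{equation}

\begin{lem}\label{lem-dec}
Let $F$ be a product of symbols $R(t)$, each with $R\in\AAA(X)$ and $\{t\}\times X\subseteq\Gamma_i^{(1)}$ for some $X$ and $i$. Then
\begin{equation}\label{dec}
\langle F\rangle_0=\Big\langle F\prod_{i<j}e^{\mathcal T_{ij}}\Big\rangle_\otimes .
\end{equation}
The same holds for absolutely convergent sums and integrals of such products.
\end{lem}

\begin{proof}
By \eqref{holder}, the series on the right is dominated by $\exp(\sum_\ell\sigma_\ell)\prod\|R\|$. By Kaplansky's density theorem, each $R$ is a bounded strong limit of polynomials, of the same parity, in fields supported in $X$. By dominated convergence it suffices to consider a product $F$ of creation and annihilation operators.

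On such products $\langle\cdot\rangle_\otimes$ obeys Wick's rule, with covariance $\mathbf G:=G\oplus\dots\oplus G$. Let $\mathbf T:=(T_{ij})$. At each order of the exponential series, the contractions form chains and loops. A chain joins two fields of $F$ through $r\geq0$ lines and gives $\mathbf G(\mathbf T\mathbf G)^r$. A loop through $r\geq1$ lines gives $-\Tr(\mathbf T\mathbf G)^r$.

From $G=D^{-1}$ we have
\begin{equation}\label{comm}
G[D,\theta]G=\theta G-G\theta .
\end{equation}
Hence, for $i\neq j$ and $j\neq l$, on the domain of $D$,
\[
T_{ij}GT_{jl}=[D,\theta_i]\,G\,[\theta'_j,D]\,(\theta_jG-G\theta_j)\,[\theta_l',D]=0 .
\]
Indeed, $[\theta'_j,D]\theta_j=0$ because $\theta'_j=1$ near the support of $\theta_j$, and $\theta_j[\theta'_l,D]=0$ because the supports are disjoint. Thus $\mathbf T\mathbf G\mathbf T=0$. Also $\Tr\mathbf T\mathbf G=0$, since $T_{ii}=0$. So all loops vanish, as do all chains with $r\geq2$. The factorials of the exponential series cancel against the orderings of the lines. Therefore the right side of \eqref{dec} is given by Wick's rule with covariance $\mathbf G+\mathbf G\mathbf T\mathbf G$.

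The diagonal blocks of this covariance equal $G$. For $i\neq j$, two applications of \eqref{comm} and the disjointness of supports give
\[
GT_{ij}G=(\theta_iG-G\theta_i)[\theta'_j,D]G=\theta_i(G\theta'_j-\theta'_jG)=\theta_iG\theta'_j .
\]
The kernels of both sides are weakly continuous in the two times. On the right this is so because the jump of $G(t)$ at $t=0$ is the identity and $\theta_i\theta'_j=0$. The equality therefore holds at all fixed times. Since $\theta_i=1$ on $\Gamma_i^{(1)}$ and $\theta'_j=1$ on $\Gamma_j^{(1)}$, any two fields of $F$ have the same covariance on both sides of \eqref{dec}.
\end{proof}

\section{Convergence of the expansion and gap of $H$}\label{sec-conv}

We now include two observables. For $i=1,2$, let $X_i$ be a non-empty connected union of cubes $Q_x$, let $0\neq O_i\in\AAA(X_i)$ be even or odd, and let $t_i$ be an integer time. Let $\hat X_i$ be the set of cells $(t_i,x)$ with $Q_x\subseteq X_i$, and assume that $\hat X_1\cap\hat X_2=\emptyset$. We put
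\[
m:=\begin{cases}2&\text{if $O_1$ and $O_2$ conserve the particle number,}\\1&\text{otherwise,}\end{cases}
\qquad\varrho(c,c'):=\gamma|n-n'|+\kappa|x-x'| .
\]
Diameters of sets of cells refer to the metric $\varrho$. We assume that $\ee(w)\leq\ee_0$, where $\ee_0$ corresponds in Theorem \ref{th-coll} to a number $\varepsilon$ chosen below. Define
\[
Z(s_1,s_2):=\Big\langle\big(1+s_1O_1(t_1)\big)\big(1+s_2O_2(t_2)\big)\prod_cE_c\Big\rangle_0,\qquad|s_i|\leq r_i:=\frac{(\varepsilon/2)^{7^{d+1}|X_i|}}{\|O_i\|} .
\]
With $\hat X_I:=\bigcup_{i\in I}\hat X_i$, we have $Z=\sum_\Gamma\langle F_\Gamma\rangle_0$, where
\[
F_\Gamma:=\sum_{I\subseteq\{1,2\}:\ \hat X_I\subseteq\Gamma}\Big(\prod_{i\in I}s_iO_i(t_i)\Big)E_{\hat X_I}\,\chi_{\Gamma\setminus\hat X_I} .
\]
Let $\Gamma_1,\dots,\Gamma_k$ be the components of $\Gamma\neq\emptyset$. Then $F_\Gamma$ is the product of the $F_{\Gamma_i}$, with the factor containing $O_1$ written first. We set
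\begin{equation}\label{activity}
z(\Gamma):=\sum_{\mathfrak g}\Big\langle F_\Gamma\prod_{\{i,j\}\in\mathfrak g}\big(e^{\mathcal T_{ij}}-1\big)\Big\rangle_\otimes ,
\end{equation}
where $\mathfrak g$ runs through the connected graphs on $\{1,\dots,k\}$. By Lemma \ref{lem-dec} and \eqref{factor},
\begin{equation}\label{polymer}
Z(s_1,s_2)=\sum_{\mathcal P}\ \prod_{\Gamma\in\mathcal P}z(\Gamma),
\end{equation}
where $\mathcal P$ runs through all families of pairwise separated, non-empty sets of cells. Note that $z(\Gamma)$ depends on $s_i$ only if $\hat X_i\subseteq\Gamma$.

\begin{lem}\label{lem-act}
For every cell $c$ and every $p\geq1$, with $C$ independent of $\varepsilon$,
\[
\sum_{\Gamma\ni c,\ |\Gamma|=p}|z(\Gamma)|\,e^{m\diam\Gamma}\leq(C\varepsilon)^p .
\]
\end{lem}

\begin{proof}
We expand the exponentials in \eqref{activity}. Each term is specified by a list of lines, which form a connected multigraph on the components. It contains one factor $\langle F_{\Gamma_i}\cdot\text{legs}\rangle_0$ for each $i$.

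\medskip\noindent
\emph{Size of the factors.} We claim that, for any number of legs,
\begin{equation}\label{vertex}
|\langle F_{\Gamma_i}\cdot\text{legs}\rangle_0|\leq4\varepsilon^{|\Gamma_i|} .
\end{equation}
The collar of $\Gamma_i$ misses $[n,n+2]\times Q_x^{(3)}$ for all $(n,x)\in\Gamma_i$. So the legs satisfy the hypothesis of Theorem \ref{th-coll}. In the term $I$ of $F_{\Gamma_i}$, the observables satisfy it for all cells outside $\hat X_I^{(3)}$. For the remaining cells we write $\chi_c=E_c-1$. This costs at most a factor $2/\varepsilon$ for each of the at most $7^{d+1}|\hat X_I|$ cells of $\hat X_I^{(3)}$, which is compensated by the bound on $s_1$ and $s_2$. There are at most four sets $I$, and \eqref{vertex} follows.

\medskip\noindent
\emph{Length of the lines.} In every non-zero term,
\begin{equation}\label{length}
\sum_\ell\varrho(b_\ell,b'_\ell)\geq m\diam\Gamma-C|\Gamma| .
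\end{equation}
To see this, take two cells that realize the diameter. We have $\diam\Gamma_i^{(7)}\leq C|\Gamma_i|$. So the lines of any simple path joining the components of these two cells have total length at least $\diam\Gamma-C|\Gamma|$. This proves \eqref{length} for $m=1$. If $m=2$, a factor vanishes unless it has equally many creation and annihilation legs. The multigraph is then Eulerian. Hence any two distinct components are joined by two edge-disjoint simple paths, and \eqref{length} follows again.

\medskip\noindent
\emph{Summation.} Let $J(c,c'):=e^{-(\gamma'-\gamma)|n-n'|-\kappa|x-x'|}$, so that $\sum_{c'}J(c,c')\leq C$. Let $\Sigma_{ij}$ be the sum of $\sigma_\ell e^{\varrho(b_\ell,b'_\ell)}$ over all lines between $\Gamma_i$ and $\Gamma_j$. By \eqref{block},
\[
\Sigma_{ij}\leq C\sum_{c\in\Gamma_i,\,c'\in\Gamma_j}J(c,c'),\qquad\sum_{i<j}\Sigma_{ij}\leq C|\Gamma| .
\]
Every connected graph contains a spanning tree, and $e^\Sigma-1\leq\Sigma e^\Sigma$. Therefore \eqref{vertex} and \eqref{length} give
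\[
|z(\Gamma)|\,e^{m\diam\Gamma}\leq(C\varepsilon)^{|\Gamma|}\sum_{\mathfrak g}\prod_{\{i,j\}\in\mathfrak g}(e^{\Sigma_{ij}}-1)\leq(C\varepsilon)^{|\Gamma|}\sum_{\mathfrak t}\prod_{\{i,j\}\in\mathfrak t}\Sigma_{ij} ,
\]
where $\mathfrak t$ runs through the trees on $\{1,\dots,k\}$. In each component we fix a spanning tree with edges of length at most $20$; on such edges $J\geq1/C$. Adding these edges, we bound the last expression by
\[
(C\varepsilon)^{|\Gamma|}\sum_{\mathfrak t\text{ tree on }\Gamma}\ \prod_{\{c,c'\}\in\mathfrak t}J(c,c') .
\]
By Cayley's formula, the sum of this quantity over the sets of $p$ cells that contain a given cell is at most $(C\varepsilon)^pC^{p-1}p^{p-2}/(p-1)!$. Since $p^{p-2}/(p-1)!\leq e^p$, the lemma follows.
\end{proof}

The derivative $\partial_{s_1}\partial_{s_2}\log Z(0,0)$ is the truncated imaginary-time correlation of $O_1$ and $O_2$ in the Gibbs state of $H^{\tau,M}$.

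\begin{thm}\label{th-decay}
If $\ee_0$ is sufficiently small, independently of $L,\beta,\tau,M$ and the observables, then
\begin{equation}\label{decay}
|\partial_{s_1}\partial_{s_2}\log Z(0,0)|\leq C^{|X_1|+|X_2|}\|O_1\|\|O_2\|\,e^{-m\varrho(\hat X_1,\hat X_2)} .
\end{equation}
\end{thm}

\begin{proof}
Write $\Gamma\nsim\Gamma'$ if the two sets are not separated. A \emph{cluster} $\mathcal C$ is a family of sets that is connected under $\nsim$, and $\mathcal C\nsim\Gamma$ means that $\Gamma'\nsim\Gamma$ for some $\Gamma'\in\mathcal C$. The theorem of Koteck\'y and Preiss \cite{KP}, applied to \eqref{polymer}, says the following. Suppose that $\mathfrak d\geq0$ and
\begin{equation}\label{KP}
\sum_{\Gamma'\nsim\Gamma}|z(\Gamma')|\,e^{|\Gamma'|+\mathfrak d(\Gamma')}\leq|\Gamma|\quad\text{for all }\Gamma .
\end{equation}
Then $Z\neq0$ and $\log Z=\sum_{\mathcal C}z^T(\mathcal C)$, where $z^T(\mathcal C)$ is an analytic function of the $z(\Gamma')$, $\Gamma'\in\mathcal C$, and
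\begin{equation}\label{KP-2}
\sum_{\mathcal C\nsim\Gamma}|z^T(\mathcal C)|\exp\Big(\sum_{\Gamma'\in\mathcal C}\mathfrak d(\Gamma')\Big)\leq|\Gamma|\quad\text{for all }\Gamma .
\end{equation}

We take $\mathfrak d(\Gamma):=m\,(\diam\Gamma+20\gamma+20\kappa)$. By Lemma \ref{lem-act}, the left side of \eqref{KP} is at most $C|\Gamma|\sum_{p\geq1}(C\varepsilon)^p$. So \eqref{KP} holds for a suitable $\varepsilon$, which we now fix; this fixes $\ee_0$.

Only clusters having a member that contains $\hat X_1$ and a member that contains $\hat X_2$ contribute to the mixed derivative. For these, $\sum_{\Gamma'\in\mathcal C}\mathfrak d(\Gamma')\geq m\varrho(\hat X_1,\hat X_2)$. By \eqref{KP-2} with $\Gamma=\hat X_1$, their sum is bounded by $|X_1|e^{-m\varrho(\hat X_1,\hat X_2)}$ for $|s_i|\leq r_i$. Cauchy's estimate multiplies this by $(r_1r_2)^{-1}$, which yields \eqref{decay}.
\end{proof}

As in \cite{DS}, the gap is deduced from the decay in imaginary time.

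\begin{thm}\label{th-main}
Let $\ee_0$ be as in Theorem \ref{th-decay}, and let $\ee(w)\leq\ee_0$. Then the Hamiltonian \eqref{ham} has the properties \textup{(i)}, \textup{(ii)} and \textup{(iii)} stated in Sect.~1.2.
\end{thm}

\begin{proof}
\emph{The regularized Hamiltonian.} The operator $H^{\tau,M}$ has compact resolvent and conserves the particle number. Choose an orthonormal basis of eigenvectors with definite particle numbers. Let $\psi_0$ be a member with lowest energy $\mathcal E_0$, and let $\psi_1$ be any other member, with energy $\mathcal E_1$. For even $\beta$ we apply Theorem \ref{th-decay} with
\[
X_1=X_2=\Lambda,\qquad O_1=|\psi_0\rangle\langle\psi_1|,\quad O_2=O_1^*,\qquad t_1=\beta/2,\quad t_2=0 .
\]
The expectations of $O_1$ and $O_2$ vanish, and \eqref{decay} becomes
\[
\frac{e^{-\beta(\mathcal E_1-\mathcal E_0)/2}}{\Tr e^{-\beta(H^{\tau,M}-\mathcal E_0)}}\leq C^{2|\Lambda|}\,e^{-m\gamma\beta/2} .
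\]
As $\beta\to\infty$ at fixed $\Lambda$, the denominator stays bounded. Hence $\mathcal E_1-\mathcal E_0\geq m\gamma$, with $m=2$ if $\psi_0$ and $\psi_1$ have the same particle number. This proves uniqueness of the ground state and (ii) for $H^{\tau,M}$. The ground-state projection is then norm-continuous in $\tau$, so its particle number equals the value $N_0$ at $\tau=0$.

Property (iii) for $H^{\tau,M}$ and finite $\beta$ is \eqref{decay} with $t_1=t_2=0$. (It is trivial if $X_1$ and $X_2$ intersect.)

\medskip\noindent
\emph{Removal of the regularization.} The forms of $H^{1,M}$ increase to the form of $H$. Fix $\zeta$ with $H_0+\zeta\geq1$. By the monotone convergence theorem for closed forms, which allows a limit that is not densely defined \cite{S1}, $(H^{1,M}+\zeta)^{-1}$ decreases strongly to $(H+\zeta)^{-1}$. All these operators are positive and bounded by the compact operator $(H_0+\zeta)^{-1}$. Dini's theorem, on the unit ball with its weak topology, shows that the convergence is in norm.

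The ground-state energies stay bounded, since the Fock vacuum has energy $0$. Hence (i) and (ii) pass to the limit, and the ground-state projections converge in norm. The operators $e^{-\beta H^{1,M}}$ converge in norm, and their eigenvalues are dominated by those of $e^{-\beta H_0}$. So they converge in trace norm, and (iii) holds for $H$ at finite $\beta$. Finally we let $\beta\to\infty$.
\end{proof}

Now let $d=2$. For $\vartheta\in\mathbb R^2$, replace $A$ by $A+\vartheta/L$, and call the resulting operators $h(\vartheta)$, $H_0(\vartheta)$ and $H(\vartheta)$. A shift of $\vartheta$ by an element of $2\pi\mathbb Z^2$ is a gauge transformation, which commutes with the interaction. Unique ground states therefore form a line bundle over $\mathbb R^2/2\pi\mathbb Z^2$. Its Chern number is the flux-averaged Hall conductance, in units of the conductance quantum; see \cite{AS}, \cite{NTW}.

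\begin{cor}\label{cor-hall}
Assume that \eqref{gap} holds for all $h(\vartheta)$ and that $\ee(w)\leq\ee_0$. Then the ground-state bundles of $H(\vartheta)$ and $H_0(\vartheta)$ have the same Chern number.
\end{cor}

\begin{proof}
Condition \eqref{smooth} does not depend on $\vartheta$. So all $H^{\tau,M}(\vartheta)$ and $H(\vartheta)$ have a unique ground state with $N_0$ particles and a gap of at least $\gamma$. For fixed $M$, varying $\tau$ gives a homotopy between the bundles of $H_0$ and $H^{1,M}$.

On the $N_0$-particle space, $H_0(\vartheta')-H_0(\vartheta)$ is form-bounded by $H_0(\vartheta)+\zeta$, for large $\zeta$, with a bound of order $|\vartheta-\vartheta'|$. As the interaction is non-negative, the resolvents of $H^{1,M}(\vartheta)$ are norm-continuous in $\vartheta$, uniformly in $M$. Their convergence as $M\to\infty$ is thus uniform for $\vartheta\in[0,2\pi]^2$. For large $M$, the ground-state projections of $H^{1,M}(\vartheta)$ and $H(\vartheta)$ are then at distance less than $1$ for all $\vartheta$, and the two bundles are isomorphic.
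\end{proof}

\appendix
\section{Appendix}\label{app}

In the first two lemmas, $\ee_0$ is smaller than a constant depending only on $d$, and $\ee(w)\leq\ee_0$.

\begin{lem}\label{lem-two}
There is a Lipschitz function $\varphi:\mathbb R^d\to[0,1]$, equal to $1$ outside $B_{3/2}$, such that $u:=|\nabla\varphi|^2+w_M\varphi^2+1-\varphi$ satisfies
\begin{equation}\label{two}
\int u\,|\psi|^2\leq\delta_1\int_{B_2}\big(|\nabla\psi|^2+|\psi|^2\big)\quad\text{for all }\psi\in H^1(B_2),\qquad\delta_1:=\frac C{|\log\ee_0|^2} .
\end{equation}
\end{lem}

\begin{proof}
Let $1-v$ be the minimizer in the definition of $\ee(w_M)$. Then $v\in H_0^1(B_2)$, $0\leq v\leq1$, and
\[
-\Delta v=\tfrac12w_M(1-v),\qquad\int|\nabla v|^2\leq\ee_0,\qquad\int v^2\leq C\ee_0 .
\]
As $w_M$ is bounded, $v\in C^1(\overline{B_2})\cap H^2(B_2)$. The function $v$ is harmonic in $B_2\setminus\overline{B_1}$. The mean value property on $\partial B_{3/2}$ and the maximum principle give $v\leq C\ee_0^{1/2}$ outside $B_{3/2}$.

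Put $v_0:=\ee_0^{1/4}$ and $v_1:=\ee_0^{1/8}\leq\frac12$. We extend $v$ by zero and define
\[
\varphi:=1\ \text{ if }v\leq v_0,\qquad\varphi:=\frac{\log(v_1/v)}{\log(v_1/v_0)}\ \text{ if }v_0\leq v\leq v_1,\qquad\varphi:=0\ \text{ if }v\geq v_1 .
\]
Then $\varphi=1$ and $u=0$ outside $B_{3/2}$. After multiplying $\psi$ by a fixed cutoff, it suffices to prove \eqref{two} for real $\psi\in H^1_0(B_2)$.

We use the Hardy inequality associated with the supersolution $(v+v_0)^{1/2}$; for this construction see \cite{DeFP}. Expanding $\int|\nabla\psi-\psi\nabla v/(2v+2v_0)|^2\geq0$ and integrating by parts, we obtain
\[
\int|\nabla\psi|^2\geq\int P\,\psi^2,\qquad P:=\frac{|\nabla v|^2}{4(v+v_0)^2}+\frac{w_M(1-v)}{4(v+v_0)} .
\]
Where $\nabla\varphi\neq0$ we have $v+v_0\leq2v$, and so $|\nabla\varphi|^2\leq16P/\log^2(v_1/v_0)$. Where $\varphi\neq0$ we have $v\leq v_1$, and so $w_M\varphi^2\leq16v_1P$. Finally, $1-\varphi$ vanishes outside $\{v>v_0\}$, a set of measure at most $C\ee_0^{1/2}$. By the H\"older and Sobolev inequalities, $\int(1-\varphi)\psi^2$ is at most $C\|\psi\|_{H^1}^2$ times a positive power of $\ee_0$. The three bounds together give \eqref{two}.
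\end{proof}

By the diamagnetic inequality $|\nabla|\psi||\leq|\nabla_A\psi|$, the bound \eqref{two} also holds for sections of $\mathcal L\otimes\mathbb C^q$, with $\nabla_A$ in place of $\nabla$ and with any centre of the ball.

\begin{lem}\label{lem-many}
There are functions $\phi_x$ with the properties stated in Sect.~2.2, including \eqref{U}.
\end{lem}

\begin{proof}
Let $\eta(y):=(1-\dist(y,Q_x))_+$ and $\eta'(y):=(1-\dist(y,Q_x^{(1)}))_+$. For $n_0\geq1$, define $\phi_x:=\phi'\phi''$, where
\[
\phi':=\min\Big\{1,\Big(2-\frac1{n_0}\sum_i\eta'(y_i)\Big)_+\Big\},\qquad\phi'':=\min_{i\neq j}\big\{1-\eta(y_i)\big(1-\varphi(y_j-y_i)\big)\big\} .
\]
We put $\phi'':=1$ if there are fewer than two particles. The function $\phi_x$ is symmetric, takes values in $[0,1]$, is Lipschitz for each particle number, and depends only on the particles in $Q_x^{(3)}$.

Let $N_x$ be the number of these particles, so that $N_x\leq K_x$. Then
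\[
1-\phi'\leq N_x/n_0,\qquad|\nabla\phi'|^2\leq N_x/n_0^2 .
\]
Almost everywhere, the gradient of $\phi''$ equals that of one of the functions in the minimum. Also, $\phi''\leq\varphi(y_j-y_i)$ whenever $y_i\in Q_x$ and $j\neq i$. Since $1-\phi_x=(1-\phi')+\phi'(1-\phi'')$, it follows that
\[
U_x\leq\frac{3N_x}{n_0}+C\,\one_{\{\phi'\neq0\}}\sum_j\sum_{i\neq j}\one_{Q_x^{(1)}}(y_i)\,u(y_j-y_i).
\]
Fix $j$. If $\phi'\neq0$, at most $2n_0$ of the particles $i\neq j$ lie in $Q_x^{(1)}$. We replace $\one_{\{\phi'\neq0\}}$ by the indicator of this last condition, which does not involve $y_j$. We then apply \eqref{two} in the variable $y_j$ to each of the at most $2n_0$ terms. The ball of radius $2$ around $y_i$ lies in $Q_x^{(3)}$, where $\xi_x=1$. Summing over $j$ gives
\[
U_x\leq(3/n_0+Cn_0\delta_1)\,K_x .
\]
The choice $n_0=\delta_1^{-1/2}$ yields \eqref{U}.
\end{proof}

The last two lemmas use interior regularity for parabolic equations, in the following form. Let $h'=\nabla_A^*\,\omega\,\nabla_A+V'$, where $\omega$ is scalar with $\frac12\leq\omega\leq1$, and where $\omega$, $V'$ and all their derivatives are bounded. On a cube of bounded size we use the radial gauge, in which all derivatives of $A$ are bounded in terms of the $b_\alpha$. Then:
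\begin{enumerate}
\item[(R)] If $(\pm\partial_t+h')f=0$ in a space-time box, every derivative of $f$ is bounded on a smaller concentric box by a constant times the $L^2$-norm of $f$ on the larger one. The constant depends only on the two boxes, the order of the derivative and the bounds on the coefficients.
\end{enumerate}

\begin{lem}\label{lem-free}
There is $c_0=c_0(d)>0$ such that \eqref{free} holds for all $\beta\geq2$.
\end{lem}

\begin{proof}
Choose $c_0$ such that $c_0\sum_j\xi_{x_j}^2\leq\frac12$ for every admissible list. Then (R) applies to $h':=h-c_0\sum_jk_{x_j}$, uniformly in the list, and $h'\geq-C$. We use the Gibbs state of $\dG(h')$ as a trial state in the variational principle for $\log Z_0$. Since $(1+e^{\beta E})^{-1}\leq e^{-2E}$ for all real $E$, this gives
\[
\log\Tr e^{-\beta\,\dG(h')}-\log Z_0\leq\beta c_0\sum_j\Tr\big(k_{x_j}(1+e^{\beta h'})^{-1}\big)\leq\beta c_0\sum_j\Tr\big(k_{x_j}e^{-2h'}\big).
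\]
In terms of Hilbert--Schmidt norms,
\[
\Tr(k_xe^{-2h'})=\|\xi_x\nabla_Ae^{-h'}\|_2^2+\|\xi_xe^{-h'}\|_2^2 .
\]
Applying (R) to $e^{-th'}f$, $0<t<2$, we see that $e^{-h'}f$ and $\nabla_Ae^{-h'}f$ are bounded pointwise by $C\|f\|$. Thus the kernels of $e^{-h'}$ and $\nabla_Ae^{-h'}$ have $L^2$-norm at most $C$ in the second variable, uniformly in the first. Both Hilbert--Schmidt norms are therefore at most $C$.
\end{proof}

\begin{lem}\label{lem-green}
There is $\kappa>0$ with the following property. If the cells $b=(n,x)$ and $b'=(n',x')$ have labels at distance at least $5$, the kernel of $G$ is smooth on the $\frac12$-neighbourhood of $b\times b'$. In the local radial gauges, its derivatives of order $k$ are bounded there by $C_k\,e^{-\gamma'|n-n'|-2\kappa|x-x'|}$. The constants are independent of $L$ and $\beta$.
\end{lem}

\begin{proof}
We start with the argument of Combes and Thomas \cite{CT}. The operator $D$ is normal, with real part $h$. So \eqref{gap} gives $\|G\|\leq1/g$. From $\|\nabla_Af\|^2\leq\operatorname{Re}\langle f,Df\rangle+C\|f\|^2$ we get $\|\nabla_AG\|\leq C$.

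Let $\rho(t,y):=\gamma'\dist(t,n')+2\kappa\rho_0(y)$, where $\rho_0$ is $\dist(y,x')$ mollified on the unit scale. Then
\[
e^\rho De^{-\rho}-D=-\partial_t\rho+2\nabla\rho\cdot\nabla_A+\Delta\rho-|\nabla\rho|^2 .
\]
The product of this operator with $G$ has norm at most $\gamma'/g+C\kappa$, which is less than $1$ for a suitable $\kappa$. A Neumann series gives $\|e^\rho Ge^{-\rho}\|\leq C$. Hence
\[
\Theta:=\|\one_{b^{(1)}}\,G\,\one_{b'^{(1)}}\|\leq Ce^{-\gamma'|n-n'|-2\kappa|x-x'|} .
\]

If $f$ is supported in $b^{(1)}$, then $D^*G^*f=0$ in $b'^{(1)}$. By (R), $|\partial^\alpha(G^*f)(z')|\leq C_\alpha\Theta\|f\|$ for $z'$ in the $\frac12$-neighbourhood of $b'$. By duality, $z\mapsto\partial_{z'}^\alpha G(z,z')$ has norm at most $C_\alpha\Theta$ in $L^2(b^{(1)})$. This function is annihilated by $D$ in $b^{(1)}$. A second application of (R) bounds all its derivatives in $z$.
\end{proof}

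\end{document}
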